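\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{klemma}{Key-Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}

\title{Poisson divisors and prime ideals of codimension one in deformation quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be an arbitrary formal Poisson structure on an affine space, and let $A$ be its Kontsevich quantization. We prove that every prime ideal of codimension one in $A$ is generated by a normal element, and that these ideals correspond bijectively to the Poisson prime divisors of $\alpha$. The divisors may have any singularities, and the bijection is given by an explicit formula. We deduce that Kontsevich's isomorphism of centers extends to the fields of fractions. For quadratic brackets this describes all hypersurfaces in the quantized projective space.
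\end{abstract}

\section*{Introduction}

This paper is about the question of which Poisson subvarieties survive deformation quantization. We answer it completely for hypersurfaces in an affine space. We begin with the statement, and then describe the two ideas on which the proof rests.

\subsection{}
Put $S=\C[x_1,\dots,x_n]$ and $\cO=S[[\hbar]]$. A \emph{formal Poisson structure} $\alpha$ is a $\C[[\hbar]]$-bilinear Poisson bracket $\{\ ,\ \}$ on $\cO$ with values in $\hbar\cO$. Kontsevich [K97] attaches to it an associative product $\star$ on $\cO$. We write $A=(\cO,\star)$. Up to isomorphism, every formal deformation of $S$ is obtained in this way.

Ideals are two-sided, and a bar denotes reduction modulo $\hbar$. An ideal $P$ is called \emph{flat} if $A/P$ has no $\hbar$-torsion. One direction of the relation between ideals and Poisson ideals is immediate.

\begin{lemma}
If $P\subset A$ is a flat ideal, then $\bar P\subset S$ is a Poisson ideal for the bracket $\alpha/\hbar \bmod \hbar$.
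\end{lemma}
\begin{proof}
For $a\in P$ and $b\in A$ the commutator $[a,b]$ lies in $P\cap\hbar A=\hbar P$. Divide by $\hbar$ and reduce.
\end{proof}

The problem is to go back, and more precisely to match the Poisson prime ideals of $\cO$ with the prime ideals of $A$.

\subsection{}
For linear brackets this is the orbit method, and the case of codimension one is classical. Duflo [D] identified the center of $U(\mathfrak g)$ with $S(\mathfrak g)^{\mathfrak g}$. Rentschler and Vergne [RV] extended the identification to semi-invariants and to the center of the enveloping field. Moeglin [M] proved unique factorization in $U(\mathfrak g)$. These results use the locally finite adjoint action of $\mathfrak g$, which a nonlinear bracket does not have. For generic quantized coordinate rings a correspondence of prime spectra was conjectured by Goodearl [G], and unique factorization is known for a large class of them [LLR]. There the tools are a torus action and a presentation by iterated Ore extensions.

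For a general bracket, Kontsevich constructed a differential operator $I=\mathrm{id}+O(\hbar)$ which maps the Poisson center isomorphically onto the center of $A$ ([K97, Section 8], [MT]). So the level sets of Casimir functions survive. Cattaneo and Felder [CF] quantized smooth coisotropic submanifolds, provided that a certain anomaly vanishes. The anomaly does occur: Willwacher [W] found a zero of a Poisson structure that cannot be quantized to a module. Hence there is no correspondence in all codimensions.

A Poisson hypersurface is in general neither smooth nor a level set of a Casimir function. For example, every component of the curve $f=0$ is Poisson for the bracket $\{x,y\}=\hbar f(x,y)$ on the plane. As far as we know, it has been open whether such hypersurfaces always survive, and whether the quantization can acquire new ones.

\subsection{}
Call $g\in A$ \emph{normal} if $\bar g\ne0$ and $g\star A=A\star g$. Call $f\in\cO$ \emph{Poisson normal} if $\bar f\neq0$ and $\{f,\cO\}\subset f\cO$. A prime ideal $P$ of $A$ or of $\cO$ has \emph{codimension one} if $\hbar\notin P$ and $\bar P$ has height one. An ideal is \emph{reflexive} if it is reflexive as a left module. For $f\in\cO$ with $\bar f\ne0$ put
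\begin{equation}\label{phi}
\Phi(f)=\exp_\star\bigl(I(\log f)\bigr).
\end{equation}
This is a series in $\hbar$ whose coefficients are rational functions, in general with poles along $\bar f=0$ (Section 2.2).

\begin{mtheorem}
Let $\alpha$ be any formal Poisson structure on $\C^n$.
\begin{itemize}
\item[(1)] Every nonzero reflexive ideal of $A$ is generated by $\hbar^e g$, where $e\geq 0$ and $g$ is normal. Every prime of codimension one is generated by a normal element.
\item[(2)] If $f$ is Poisson normal, then $\Phi(f)$ has no poles and is normal in $A$. Every normal element is $\Phi(f)$ for a unique Poisson normal $f$.
\item[(3)] The rule $f\cO\mapsto\Phi(f)\star A$ respects products of ideals and reduction modulo $\hbar$. It gives a bijection from the Poisson primes of codimension one in $\cO$ to the primes of codimension one in $A$.
\item[(4)] The operator $I$ is an isomorphism from the Poisson center of the field $\Frac\cO$ onto the center of the skew field $\Frac A$.
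\end{itemize}
\end{mtheorem}

For quadratic $\alpha$ the algebra $A$ is the completed coordinate ring of a noncommutative projective space. Such algebras are classified for $n\le4$ [ATV, P], while for $n\ge 5$ no classification is available [MPS]. In Section 5 we describe their graded primes of codimension one for all $n$. In particular, a bracket with nonzero Pfaffian produces a normal element of degree $n$. For $n=3$ this is the cubic element of Artin, Tate and Van den Bergh.

\subsection{}
Part (1) is a noncommutative form of the Auslander--Buchsbaum theorem, and it does not use formality. The danger is that the reduction $\bar P$ of a reflexive ideal has embedded components of codimension two. For one-sided ideals this really happens; the non-principal left ideals of the Weyl algebra are the standard example. If $P$ is two-sided, then right multiplications lift every endomorphism of $\bar P$. This forces $\Ext^1(P,P)$ to have no $\hbar$-torsion. On the other hand, reflexivity makes this group $\hbar$-torsion at a point of codimension two. So the group vanishes, and $P$ is free at that point. The argument adapts the freeness criterion of Auslander and Goldman [AG, Theorem 4.4].

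\subsection{}
For part (2) we enlarge the space by one coordinate $s$, and extend the bracket so that $e^sf$ becomes a Casimir function. Adjoining a variable to turn a semi-invariant into an invariant is an old device in the theory of enveloping algebras. What makes it work here is that the weights in Kontsevich's formula do not depend on the dimension, so the enlarged quantization contains $A$ itself as a subalgebra. The theorem on the center, applied upstairs, then shows that the poles in \eqref{phi} cancel. The same identity read backwards gives the converse.

\subsection{}
We claim nothing about subvarieties of codimension two or more. The theorem behind part (1) is proved for deformations of arbitrary regular domains, but parts (2)--(4) are proved only for the affine space.

Here is the plan. Section 1 treats reflexive ideals and proves part (1). Section 2 collects what we need from Kontsevich's theory and defines $\Phi$. Section 3 contains the computation with the extra coordinate. In Section 4 we finish the proof of the Main Theorem, and Section 5 is devoted to quadratic brackets. Statements are cited by the number of the subsection that contains them.

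\section{Reflexive ideals in a deformation of a regular ring}

\subsection{}
In Sections 1.1--1.5, $A$ is any ring with a central non-zero-divisor $\hbar$ such that $A$ is $\hbar$-adically complete and $\bar A=A/\hbar A$ is a commutative regular noetherian domain. We write the product by juxtaposition, and use the terminology of the Introduction. The ring $A$ is a noetherian domain, and the $\hbar$-adic valuation $v$ extends to its skew field of fractions $D$.

Let $M$ and $N$ be finitely generated modules without $\hbar$-torsion. A projective resolution of $M$ reduces to one of $\bar M$. So the sequence $0\to N\xrightarrow{\hbar}N\to\bar N\to0$ gives an exact sequence
\begin{equation}\label{les}
\Hom_A(M,N)\to\Hom_{\bar A}(\bar M,\bar N)\to\Ext^1_A(M,N)\xrightarrow{\ \hbar\ }\Ext^1_A(M,N)\to\Ext^1_{\bar A}(\bar M,\bar N),
\end{equation}
in which the first map has kernel $\hbar\Hom_A(M,N)$. Conversely, by Nakayama's lemma a resolution of $\bar M$ by finitely generated projective modules lifts to a resolution of $M$ of the same length. In particular $M$ is projective if $\bar M$ is. For a flat ideal $P$ we have $P/\hbar P=\bar P$.

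For a nonzero ideal $P$ we identify the dual and the double dual with
\[
P^*=\{q\in D: Pq\subset A\},\qquad P^{**}=\{a\in D: aP^*\subset A\}.
\]
Thus $P^{**}$ is a reflexive ideal containing $P$.

\begin{lemma}
A reflexive ideal $P\not\subset\hbar A$ is flat. Hence every nonzero reflexive ideal is a power of $\hbar$ times a flat reflexive ideal.
\end{lemma}
\begin{proof}
The ideal $P$ contains an element of valuation $0$, so $v(q)\ge0$ for all $q\in P^*$. Suppose that $a\in A$ and $\hbar a\in P$. For $q\in P^*$ the element $\hbar aq$ lies in $A$ and has positive valuation. Hence $aq\in A$. Therefore $a\in P^{**}=P$.
\end{proof}

\subsection{Localization}
We recall the standard completed localization at a prime $\p\subset\bar A$; see [LVO, Chapter IV]. Inner derivations of $A/\hbar^k$ are nilpotent. So the elements whose reduction is not in $\p$ form a left and right Ore set in $A/\hbar^k$. Let $\Lambda$ be the inverse limit of the localizations. It is a local ring of the kind considered in Section 1.1, with $\bar\Lambda=\bar A_\p$. By the local criterion of flatness, it is flat over $A$ on both sides.

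Let $P\subset A$ be a nonzero flat ideal, and put $M=\Lambda P=\Lambda\otimes_AP$. Modulo each $\hbar^k$ this is a two-sided ideal, because Ore localization of a noetherian ring takes ideals to ideals [McR, 2.1.16]. Left ideals of $\Lambda$ are closed, so $M$ is two-sided. It is flat, and $\bar M=\bar P_\p$. Flat base change gives $M^{**}=\Lambda\otimes_AP^{**}$. In particular $M$ is reflexive if $P$ is.

\subsection{Points of codimension two}
\begin{proposition}
Suppose that $\bar\Lambda$ is a regular local ring of dimension two. Then a nonzero flat reflexive ideal $M\subset\Lambda$ is free as a left module.
\end{proposition}
\begin{proof}
The ideal $\bar M$ has projective dimension at most one. Lifting its minimal resolution, we get
\[
0\to F_1\to F_0\to M\to0,
\]
with $F_0,F_1$ free and with the entries of the matrix in the maximal ideal. Put
\[
C=\Ext^1_\Lambda(M,\Lambda)=\mathrm{coker}(F_0^*\to F_1^*).
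\]
It suffices to show that $C=0$, for then $F_1=0$ by Nakayama's lemma. The module $\bar C=\Ext^1_{\bar\Lambda}(\bar M,\bar\Lambda)$ has finite length, because $\bar M$ is free at the primes of height at most one.

\emph{First we show that $C$ is killed by a power of $\hbar$.} Dualizing the exact sequence $0\to M^*\to F_0^*\to F_1^*\to C\to0$ gives
\[
\Ext^2_\Lambda(C,\Lambda)=\mathrm{coker}(F_0\to M^{**})=0.
\]
Let $T\subset C$ be the submodule of elements killed by a power of $\hbar$, and let $C'=C/T$. Since $C'$ has no $\hbar$-torsion, $\bar T$ embeds in $\bar C$. Hence $T$ has finite length. For the residue field $k$ we have $\Ext^1_\Lambda(k,\Lambda)=\Hom_{\bar\Lambda}(k,\bar\Lambda)=0$, and so $\Ext^1_\Lambda(T,\Lambda)=0$. It follows that $\Ext^2_\Lambda(C',\Lambda)$ embeds in $\Ext^2_\Lambda(C,\Lambda)=0$.

Suppose that $C'\ne0$. Then $\bar C'$ is a nonzero module of finite length, so its minimal resolution has length exactly two. Lift it to a resolution of $C'$. The last matrix has entries in the maximal ideal, whence $\Ext^2_\Lambda(C',\Lambda)\ne0$. This is a contradiction. So $C=T$.

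\emph{Now we use that $M$ is two-sided.} The group
\[
E=\Ext^1_\Lambda(M,M)=C\otimes_\Lambda M
\]
is killed by a power of $\hbar$. The ring $\bar\Lambda$ is normal, so $\End_{\bar\Lambda}(\bar M)=\bar\Lambda$. Multiplication by $\bar a$ on $\bar M$ lifts to right multiplication by $a$ on $M$. Thus for $N=M$ the first map in \eqref{les} is surjective, and $\hbar$ is injective on $E$. Therefore $E=0$. If $C$ were nonzero, both $C$ and $M$ would map onto $k$, and $E$ would map onto $k\otimes_\Lambda k=k$. Hence $C=0$.
\end{proof}

\subsection{The global statement}
\begin{theorem}
If $P\subset A$ is a nonzero flat reflexive ideal, then $\bar P$ is an invertible ideal of $\bar A$.
\end{theorem}
\begin{proof}
By Section 1.2 and Proposition 1.3, $\bar P$ is principal at every prime of height at most two. The ideal $\bar P^{**}$ is invertible because $\bar A$ is regular, and $Q=\bar P^{**}/\bar P$ is supported in codimension at least three. Hence
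\[
\Ext^1_{\bar A}(\bar P,\bar A)=\Ext^2_{\bar A}(Q,\bar A)=0.
\]
Apply \eqref{les} with $M=P$ and $N=A$. It shows that $\hbar$ is surjective on the finitely generated right module $\Ext^1_A(P,A)$, which therefore vanishes. The same sequence now gives $P^*/\hbar P^*=\bar P^*$, and this module is projective. So $P^*$ is projective, and so are $P=P^{**}$ and $\bar P$.
\end{proof}

\subsection{Factorization}
\begin{corollary}
Suppose in addition that $\bar A$ is factorial.
\begin{itemize}
\item[(a)] Every nonzero flat reflexive ideal is of the form $gA$ with $g$ normal.
\item[(b)] Every prime of codimension one is of this form.
\item[(c)] The ideals $gA$, with $g$ normal, form a commutative monoid. Its indecomposable elements are the primes of codimension one, and they generate it.
\end{itemize}
\end{corollary}
\begin{proof}
(a) By Theorem 1.4, $\bar P=\bar g\bar A$ for some $g\in P$. Nakayama's lemma, applied on each side, gives $P=gA=Ag$.

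(b) Such a prime $P$ is flat. By Lemma 1.1 and (a), $P^{**}=gA$ with $g$ normal. Localize at a prime of height one containing $\bar P$. There $\bar P$ becomes principal, so $\Lambda P$ is free and $\Lambda P^{**}=\Lambda P\ne\Lambda$. Hence $\bar g$ is not a unit. Write $P=gB$, where $B=g^{-1}P$ is an ideal of $A$. Since $P$ is prime, either $g\in P$ or $B\subset P=gB$. The second case gives $\bar B\subset\bar g\bar B$ with $\bar B\ne0$, which is impossible in a noetherian domain. So $P=gA$.

(c) Let $g$ be normal and not a unit. The ideal $gA$ is flat, and it contains a product of primes $P_i$ which are minimal over it. None of them contains $\hbar$. Indeed, if $\hbar\in P_1$, we could replace each factor $P_1$ by $\hbar$ and cancel it by flatness. Then $P_1$ would contain a product of the other minimal primes, which is absurd.

Reduce the inclusion modulo $\hbar$, and take a prime of height one containing $\bar g$. It contains some $\bar P_i$. By (b), $P_i=pA$ with $p$ normal. Then $g=pg_1$ with $g_1$ normal. By induction on the number of prime factors of $\bar g$, the ideal $gA$ is a product of primes of codimension one.

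Such a prime $pA$ is indecomposable: if $pA=gA\cdot hA$, then one of $g,h$ lies in $pA$, and the other is then a unit. Finally, let $pA\ne qA$ be two such primes. Then $q\notin pA$, since $qA$ is indecomposable. The element $p'=q^{-1}pq$ is normal, and $qA\cdot p'A=pqA\subset pA$. Hence $p'\in pA$, that is, $pqA\subset qpA$. By symmetry the two products are equal.
\end{proof}

Together with Lemma 1.1, this proves part (1) of the Main Theorem.

\subsection{Rings that are not complete}
Theorem 1.4 remains true if completeness of $A$ is replaced by the assumption that $A$ is noetherian. Indeed, the $\hbar$-adic completion is flat over $A$. So the completion of $P$ is again a flat reflexive ideal, and it has the same reduction.

\begin{remark}
This applies to the Rees ring of a Zariskian filtered ring $\mathcal R$ [LVO] for which $\gr\mathcal R$ is a polynomial ring over a field. Let $P\subset\mathcal R$ be a nonzero reflexive ideal. Its Rees ideal $\widetilde P$ is flat. It is also reflexive, because $\widetilde P^{**}/\widetilde P$ has no $\hbar$-torsion and vanishes when $\hbar$ is inverted. Hence $\gr P$ is principal, and $P=g\mathcal R=\mathcal Rg$ for any $g\in P$ whose symbol generates $\gr P$. Examples are the enveloping algebras of finite-dimensional Lie algebras over any field, and the Iwasawa algebras $\mathbb F_p[[G]]$ of uniform pro-$p$ groups, whose reflexive ideals were studied in [AWZ].
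\end{remark}

\section{Kontsevich's formulas and the map $\Phi$}

\subsection{}
From now on $A=(\cO,\star)$ is as in the Introduction. Let $\U_k$ be the Taylor components of Kontsevich's formality morphism. For a function $F$ and a vector field $\xi$ put
\begin{gather*}
a\star b=ab+\sum_{k\ge1}\frac1{k!}\,\U_k(\alpha,\dots,\alpha)(a,b),\\
I(F)=\sum_{k\ge0}\frac1{k!}\,\U_{k+1}(F,\alpha,\dots,\alpha),\qquad
J(\xi)=\sum_{k\ge0}\frac1{k!}\,\U_{k+1}(\xi,\alpha,\dots,\alpha).
\end{gather*}
Then $I(F)=F+O(\hbar)$ is a function, and $J(\xi)=\xi+O(\hbar)$ is a differential operator. We normalize the bracket so that it is the part of the commutator $[a,b]=a\star b-b\star a$ that is linear in $\alpha$, and write $\xi_F=\{F,\cdot\}$. We use three facts from [K97]. The last one is proved in Section 8 there, and in detail in [MT].
\begin{itemize}
\item[(K1)] Each $\U_k$ is a sum over graphs, with weights independent of $n$. The edges are labelled by coordinates in all possible ways. The labels of the edges leaving a vertex select a component of the polyvector field placed there. Each edge differentiates whatever is placed at its endpoint.
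\item[(K2)] $[I(F),a]=J(\xi_F)(a)$ for all functions $F$ and $a$.
\item[(K3)] If $\xi_F=\xi_{F'}=0$, then $I(FF')=I(F)\star I(F')$. In particular $I(1)=1$.
\end{itemize}
Facts (K2) and (K3) come from identities between polydifferential operators. So they hold for rational functions and for formal power series as well as for polynomials.

\subsection{}
Fix a point $p\in\C^n$. Let $R=\C[[x-p]][[\hbar]]$, with maximal ideal $\m$. It contains $\cO$, and $\cO\cap\hbar R=\hbar\cO$. The operations $\star$, $I$ and $J$ extend to $R$, and all commutators in $R$ are divisible by $\hbar$. A term of order $\hbar^j$ involves at most $2j$ derivatives. Hence these operations are continuous, and star products of $k$ elements of $\m$ tend to zero as $k\to\infty$. The usual series therefore define mutually inverse bijections
\[
\exp_\star\colon\m\to1+\m,\qquad\log_\star\colon1+\m\to\m .
\]

Call an operator on $R$, or on $R^n$, \emph{unipotent} if it has the form $\mathrm{id}+\sum_{k\ge1}\hbar^kT_k$, where the $T_k$ are differential operators with polynomial coefficients. Its inverse is again unipotent. So for a unipotent operator $T$ on $R$,
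\begin{equation}\label{unip}
T(h)\in\cO\iff h\in\cO,
\end{equation}
and similarly on $R^n$. The operator $I$ is unipotent. So is the operator which takes the components of $\xi$ to $(J(\xi)x_1,\dots,J(\xi)x_n)$.

Let $f\in\cO$ with $\bar f\ne0$. Choose $p$ such that $c=\bar f(p)\ne0$. The precise meaning of \eqref{phi} is
\[
\Phi(f)=c\,\exp_\star\bigl(I(\log(f/c))\bigr)\in R .
\]

\begin{lemma}
The series $\Phi(f)$ is the expansion at $p$ of an element of $S[1/\bar f][[\hbar]]$ that does not depend on $p$ and reduces to $\bar f$. The map $\Phi$ is injective, and $\Phi(\lambda f)=\lambda\Phi(f)$ for $\lambda\in\C^\times$.
\end{lemma}
\begin{proof}
Put $G=I(\log(f/c))$. Since $I(1)=1$, we have $G=\log(\bar f/c)+\hbar G'$, where $G'\in S[1/\bar f][[\hbar]]$ is independent of $p$. Write $\exp_\star(tG)=(\bar f/c)^t\,w(t)$. The equation $\frac{d}{dt}\exp_\star(tG)=G\star\exp_\star(tG)$ takes the form
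\[
w'=\hbar M(w),\qquad w(0)=1.
\]
Here $M$ is a series in $\hbar$ of differential operators with coefficients in $S[1/\bar f][t]$, independent of $p$. Solving order by order gives $w\in1+\hbar S[1/\bar f][t][[\hbar]]$, and $\Phi(f)=\bar f\,w(1)$. The other assertions are clear from the definition, since $\log$, $I$ and $\exp_\star$ are injective.
\end{proof}

\subsection{}
Let $\mathfrak L$ be the space of all $G\in\m$ such that $[G,A]\subset A$. It contains $\hbar A$.

\begin{lemma}
If $G_1,G_2\in\mathfrak L$ and $[G_1,G_2]\in A$, then
\[
\log_\star\bigl(\exp_\star G_1\star\exp_\star G_2\bigr)\in G_1+G_2+\hbar A .
\]
\end{lemma}
\begin{proof}
An iterated commutator of length $k\ge2$ in $G_1$ and $G_2$ lies in $A\cap\hbar^{k-1}R=\hbar^{k-1}A$. Apply the Campbell--Hausdorff formula.
\end{proof}

\section{The computation with an extra coordinate}

\subsection{}
\begin{klemma}
Let $F\in\m$ and $G=I(F)$.
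\begin{itemize}
\item[(a)] The vector field $\xi_F$ has coefficients in $\cO$ if and only if $G\in\mathfrak L$.
\item[(b)] Suppose that these conditions hold. Then $e^F\in\cO$ if and only if $\exp_\star G\in A$.
\end{itemize}
\end{klemma}

Part (a) is quick. If $\xi_F$ has coefficients in $\cO$, then $J(\xi_F)$ preserves $\cO$, and $G\in\mathfrak L$ by (K2). Conversely, if $G\in\mathfrak L$, then $J(\xi_F)x_i=[G,x_i]\in\cO$ for all $i$. By \eqref{unip}, the components of $\xi_F$ lie in $\cO$. The rest of this Section proves (b).

\subsection{The enlarged Poisson structure}
Add a coordinate $s$, and define a bivector $\tilde\alpha$ on $\C^{n+1}$ by keeping the brackets $\{x_i,x_j\}$ and setting
\[
\{s,x_i\}=-\xi_F(x_i).
\]
Its coefficients lie in $\hbar\cO$ and do not depend on $s$. In $R[[s]]$ the function $s+F$ commutes with every $x_i$. It also commutes with $s$, because $\{F,s\}=\xi_F(F)=0$. So in the formal coordinates $(x,s+F)$ the bivector $\tilde\alpha$ is the product of $\alpha$ with the zero bracket on a line. Hence $\tilde\alpha$ is a formal Poisson structure, and $s+F$ is a Casimir function for it. Let $\tilde\star$ and $\tilde I$ be the corresponding operations on $R[[s]]$.

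\begin{lemma}
\begin{itemize}
\item[(i)] On $R$ we have $\tilde\star=\star$ and $\tilde I=I$.
\item[(ii)] There is a unipotent operator $T_1$ on $R$ such that $\tilde I(e^sh)=e^sT_1(h)$ for all $h\in R$.
\item[(iii)] We have $\tilde I(s)=s+b$ with $b\in\hbar\cO$. There is a unipotent operator $T_2$ on $R$ such that $h\,\tilde\star\,\exp_{\tilde\star}(s+b)=e^sT_2(h)$ for all $h\in R$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Use (K1). If the arguments do not depend on $s$, then nothing placed at any vertex depends on $s$. So a labelling in which some edge carries $s$ contributes zero. The remaining labellings involve only the components of $\alpha$, and the weights are the same in dimensions $n$ and $n+1$.

(ii) The operator $\tilde I$ is $\mathrm{id}+O(\hbar)$, and its coefficients are polynomials independent of $s$. The operator $T_1$ is obtained from it by replacing $\partial/\partial s$ with $1$.

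(iii) The first assertion follows from this description of $\tilde I$ and from $\tilde I(1)=1$. Since $1$ is the unit for $\tilde\star$, for $w\in R$ we have
\[
(s+b)\,\tilde\star\,(e^{ts}w)=e^{ts}\bigl(sw+\hbar M(w)\bigr),
\]
where $M$ is a series in $\hbar$ of differential operators in $x$ with coefficients in $S[t]$. Let $w(t)\in1+\hbar S[t][[\hbar]]$ be the solution of $w'=\hbar M(w)$ with $w(0)=1$. Then $e^{ts}w(t)$ solves the differential equation that defines $\exp_{\tilde\star}(t(s+b))$. So
\[
\exp_{\tilde\star}(s+b)=e^su,\qquad u=w(1)\in1+\hbar\cO .
\]
The operator $T_2(h)=e^{-s}\bigl(h\,\tilde\star\,(e^su)\bigr)$ has polynomial coefficients independent of $s$, and it is the identity modulo $\hbar$.
\end{proof}

\subsection{End of the proof of the Key-Lemma}
By (K2) for $\tilde\alpha$, the element
\[
\tilde I(s+F)=G+(s+b)
\]
is central. In particular it commutes with $G$, and so $s+b$ commutes with $G$. Apply (K3) to the powers of the Casimir function $s+F$, and use continuity. We obtain
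\[
\tilde I\bigl(e^{s+F}\bigr)=\exp_{\tilde\star}(G+s+b)=\exp_\star(G)\ \tilde\star\ \exp_{\tilde\star}(s+b).
\]
By Lemma 3.2 this is the identity
\begin{equation}\label{main}
T_1\bigl(e^F\bigr)=T_2\bigl(\exp_\star G\bigr).
\end{equation}
Both operators are unipotent, so (b) follows from \eqref{unip}. \qed

\section{Proof of the Main Theorem}

Part (1) was proved in Section 1.5. Whenever finitely many elements with nonzero reductions are considered below, we choose a point $p$ at which these reductions do not vanish. We then rescale the elements by constants so that they lie in $1+\m$. By Lemma 2.2 this is harmless.

\subsection{Normal elements}
Let $f$ be Poisson normal. Put $F=\log f$ and $G=I(F)$. The vector field $\xi_F=\{f,\cdot\}/f$ has coefficients in $\cO$. By the Key-Lemma, $G\in\mathfrak L$, and $g=\Phi(f)=\exp_\star G$ lies in $A$. Conjugation by $g^{\pm1}$ on $R$ equals $\exp(\pm\ad G)$. This series converges $\hbar$-adically and preserves $A$. Hence $g$ is normal.

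Conversely, let $g$ be normal. Put $G=\log_\star g$ and $F=I^{-1}(G)$. Conjugation by $g$ is an automorphism $\varphi$ of $R$ which preserves $A$ and is the identity modulo $\hbar$. Therefore
\begin{equation}\label{logphi}
\ad G=\sum_{k\ge1}\frac{(-1)^{k-1}}{k}(\varphi-1)^k
\end{equation}
preserves $A$, that is, $G\in\mathfrak L$. By the Key-Lemma, $\xi_F$ has coefficients in $\cO$, and $f=e^F$ lies in $\cO$. Then $\{f,a\}=f\,\xi_F(a)\in f\cO$ for all $a\in\cO$. So $f$ is Poisson normal and $\Phi(f)=g$. Uniqueness follows from Lemma 2.2. Part (2) is proved.

\subsection{Ideals and their products}
Let $f_1,f_2$ be Poisson normal. Put $g_i=\Phi(f_i)$, $F_i=\log f_i$ and $G_i=I(F_i)\in\mathfrak L$. The units of $S$ are constants. So the units of $\cO$ in $1+\m$ form the set $\exp(\hbar\cO)$, and those of $A$ form the set $\exp_\star(\hbar A)$. We claim that
\[
f_1\cO=f_2\cO\iff F_1-F_2\in\hbar\cO\iff G_1-G_2\in\hbar A\iff g_1\star A=g_2\star A .
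\]
The first equivalence is clear, and the second holds because $I$ is unipotent. If $G_1-G_2\in\hbar A$, then $[G_2,G_1]\in A$, and Lemma 2.3 applied to $-G_2$ and $G_1$ shows that $g_2^{-1}\star g_1\in\exp_\star(\hbar A)$. Conversely, if $g_1=g_2\star\exp_\star(\hbar a)$ with $a\in A$, then Lemma 2.3 applied to $G_2$ and $\hbar a$ gives $G_1\in G_2+\hbar A$.

Thus $f\cO\mapsto\Phi(f)\star A$ is a well-defined bijection between the ideals generated by Poisson normal elements and those generated by normal elements. By Lemma 2.2 it preserves the reduction modulo $\hbar$.

\begin{lemma}
We have $g_1\star g_2\star A=\Phi(f_1f_2)\star A$.
\end{lemma}
\begin{proof}
Let $\varphi$ be conjugation by $g_1$. By Corollary 1.5(c), the ideals generated by $g_1$ and $g_2$ commute. So $\varphi(g_2)=g_2\star u$ for a unit $u$ of $A$, and $u\equiv1\bmod\hbar$. Lemma 2.3 gives
\[
\varphi(G_2)=\log_\star(g_2\star u)\in G_2+\hbar A .
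\]
Hence $(\varphi-1)G_2\in\hbar A$, and \eqref{logphi} shows that $[G_1,G_2]\in\hbar A$. Applying Lemma 2.3 once more, we find $a\in A$ such that
\[
g_1\star g_2=\exp_\star(G_1+G_2+\hbar a)=\Phi\bigl(f_1f_2\,e^{\hbar I^{-1}(a)}\bigr).
\]
The last factor is a unit of $\cO$.
\end{proof}

So the bijection is an isomorphism of monoids, and it matches their indecomposable elements. In $A$ these are the primes of codimension one, by Corollary 1.5(c).

The same Corollary, applied to the commutative ring $\cO$, shows that $\cO$ is factorial and that its primes of codimension one are principal. Every prime factor of a Poisson normal element is Poisson normal. Indeed, let $f=q^eh$ with $q$ prime, $e\geq1$ and $q\nmid h$. Then
\[
\frac{\{f,a\}}{f}=e\,\frac{\{q,a\}}{q}+\frac{\{h,a\}}{h}
\]
lies in $\cO$, which forces $q\mid\{q,a\}$. Hence the indecomposable elements on the Poisson side are the Poisson primes of codimension one. Part (3) is proved.

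\subsection{The center of the skew field}
Both $\Frac\cO$ and $\Frac A$ lie in $\C(x_1,\dots,x_n)((\hbar))$, which is a skew field for the product $\star$. The operator $I$ is injective and $\C((\hbar))$-linear on this space, and it is multiplicative on Casimir functions by (K3). It remains to find the image of the Poisson center of $\Frac\cO$. We may ignore powers of $\hbar$ and constant factors.

Let $f_2/f_1$ be a Casimir function, written in lowest terms. From $f_1\{f_2,a\}=f_2\{f_1,a\}$ we see that $f_1$ and $f_2$ are Poisson normal. In the notation of Section 4.2, $F_2-F_1$ is a Casimir function. So $G_2-G_1$ is central by (K2), and by (K3)
\begin{equation}\label{frac}
I(f_2/f_1)=\exp_\star(G_2-G_1)=g_1^{-1}\star g_2 .
\end{equation}
This is a central element of $\Frac A$.

Conversely, let $z\ne0$ be central in $\Frac A$. The denominators of $z$ form a nonzero ideal $A\cap Az^{-1}$. It is reflexive, being an intersection of two free submodules of rank one in $\Frac A$. By part (1), up to a power of $\hbar$ we have $z=g_1^{-1}\star g_2$ with $g_1$ normal and $g_2\in A$, $\bar g_2\neq0$. The element $g_2=g_1\star z$ is normal as well. By part (2), $g_i=\Phi(f_i)$.

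Since $A$ is dense in $R$, the element $z$ is central in $R$. Hence $G_2-G_1=\log_\star z$ is central. By (K2) we get $J(\xi_{F_2-F_1})=0$, and so $\xi_{F_2-F_1}=0$. Thus $f_2/f_1$ is a Casimir function, and $z=I(f_2/f_1)$ by \eqref{frac}. This proves part (4) and completes the proof of the Main Theorem. \qed

\section{Quadratic brackets}

\subsection{Hypersurfaces in a quantized projective space}
Suppose that the coefficients of $\alpha$ are homogeneous quadratic polynomials in $x$. Then $\star$ preserves the degree, and
\[
A^{\gr}=\bigoplus_{k\ge0}S_k[[\hbar]]
\]
is a noetherian graded algebra with completion $A$. Every flat graded deformation of $S$ over $\C[[\hbar]]$ is isomorphic to one of this form [K01, Section 2.3]. Put $K=\C((\hbar))$ and $A_K=A^{\gr}[\hbar^{-1}]$.

\begin{theorem}
Every graded prime $P\subset A_K$ such that $A_K/P$ has Gelfand--Kirillov dimension $n-1$ is generated by a homogeneous normal element. The map $\Phi$ gives a degree-preserving bijection from the set of irreducible hypersurfaces in $\mathbb P^{n-1}_K$ whose homogeneous ideal is Poisson for $\alpha$ onto the set of these primes.
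\end{theorem}
\begin{proof}
The graded primes of $A_K$ correspond to the graded primes $P'\subset A^{\gr}$ that do not contain $\hbar$. The algebras $A_K/P$ and $S/\bar P'$ have the same Hilbert function. So the condition on the dimension says that $\bar P'$ has height one.

By Section 1.6, Theorem 1.4 holds for $A^{\gr}$. Nakayama's lemma holds for finitely generated graded $A^{\gr}$-modules. Double duals of graded ideals are graded, and so are the primes minimal over them. Hence the proof of Corollary 1.5 applies to graded ideals of $A^{\gr}$ and homogeneous normal elements. In particular, the primes in question are the indecomposable ideals generated by such elements.

A homogeneous element is normal in $A^{\gr}$ if and only if it is normal in $A$. The bivector $\alpha$ is invariant under dilations of $\C^n$, so $\Phi$ commutes with dilations. It is also injective and commutes with multiplication by constants. Therefore $f$ is homogeneous of degree $d$ if and only if $\Phi(f)$ is. So the isomorphism of monoids from Section 4.2 restricts to the ideals with homogeneous generators. By Gauss's lemma and the end of Section 4.2, the indecomposable elements on the Poisson side correspond to the irreducible Poisson hypersurfaces over $K$.
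\end{proof}

\subsection{The anticanonical normal element}
Let $E$ be the Euler vector field. For a quadratic Poisson bivector $\pi$ define its \emph{Pfaffian} $\Pf(\pi)$, a form of degree $n$, by
\[
\Pf(\pi)\,\partial_1\wedge\dots\wedge\partial_n=
\begin{cases}\pi^{m},&n=2m,\\ E\wedge\pi^{m},&n=2m+1.\end{cases}
\]
The right-hand side is invariant under every Hamiltonian vector field $\xi_a$. For even $n$ this is clear. For odd $n$ it holds because $[E,\xi_a]=\xi_{E(a)}$, and $\xi_b\wedge\pi^m=0$ for all $b$. Thus $\xi_a(\Pf(\pi))=\Pf(\pi)\operatorname{div}\xi_a$.

Consequently, if $\Pf(\alpha)\ne0$, then after division by a power of $\hbar$ it is Poisson normal, and $A^{\gr}$ has a normal element of degree $n$. This also has a consequence for algebras over $\C$.

\begin{corollary}
Let $(B_c)_{c\in C}$ be an algebraic family of quadratic algebras with $n$ generators and $\binom n2$ relations over a smooth irreducible curve $C$. Assume that $B_o=S$ for some $o\in C$, and that the generic member has Hilbert series $(1-t)^{-n}$. Assume also that the leading term of the commutator at $o$ is a bracket with nonzero Pfaffian. Then every $B_c$ which is a domain with Hilbert series $(1-t)^{-n}$ has a nonzero normal element of degree $n$.
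\end{corollary}
\begin{proof}
The completion of the family at $o$ is a flat graded deformation of $S$, so it is isomorphic to some $A^{\gr}$. The leading term of $\alpha$ is the given bracket, so $\Pf(\alpha)\ne0$. Hence $A_K$ has a normal element of degree $n$.

Let $C^\circ\subset C$ be the open set over which the components of degrees $n$ and $n+1$ have the generic dimension. Over $C^\circ$ these components form vector bundles. The pairs $(c,[g])$ with $g\in(B_c)_n$ and
\[
\dim\bigl((B_c)_1\,g+g\,(B_c)_1\bigr)\le n
\]
form a closed subset of a projective bundle over $C^\circ$. This subset has a point over $K$, so it maps onto $C^\circ$. If $B_c$ is a domain, both summands have dimension $n$, and hence they coincide. As $B_c$ is generated in degree one, $g$ is normal.
\end{proof}

\end{document}
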